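\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts,mathtools}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\fN}{\mathfrak N}
\newcommand{\fT}{\mathfrak T}
\newcommand{\ft}{\mathfrak t}
\newcommand{\bfR}{\mathbf R}
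\newcommand{\bfK}{\mathbf K}
\newcommand{\one}{\mathbf 1}
\newcommand{\Aoff}{A_2^{\mathrm{off}}}
\newcommand{\dual}{\mathrm{dual}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\title[A two-weight theorem for arbitrary measures]
{Two-weight $T1$ theorem for fractional Riesz transforms
---\\ {\small arbitrary measures and the sharp kernel smoothness}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42B20; Secondary 42B25, 35J05}
\keywords{fractional Riesz transforms, two-weight inequalities,
$T1$ conjecture, Calder\'on--Zygmund kernels, common point masses}

\begin{document}
\raggedbottom

\begin{abstract}
Let $0\leq\alpha<n$. For every pair of locally finite positive Borel
measures $\sigma,\omega$ on $\R^n$, we prove that the $\alpha$-fractional
Riesz vector is bounded from $L^2(\sigma)$ to $L^2(\omega)$ exactly when
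an $A_2$ condition for separated cubes and the two cube testing conditions
hold. This removes the hypothesis of Li, Shen, Sawyer and Wick that one
measure is carried by a $C^{1,\mathrm{Dini}}$ curve. No energy, pivotal or
doubling condition is assumed.

More generally, for a Calder\'on--Zygmund kernel of smoothness $\kappa>0$,
boundedness follows from testing and a Muckenhoupt condition with a Poisson
tail of order $\kappa$. Hence the conditions in the general $T1$ conjecture
of Sawyer, Shen and Uriarte-Tuero are sufficient whenever
$\kappa\geq n-\alpha$. For every $0<\kappa<n-\alpha$, we construct an
elliptic kernel for which they are not sufficient.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Given a singular integral $T$ on $\R^n$ and locally finite positive Borel
measures $\sigma$ and $\omega$, one would like to decide whether
$\|T(f\sigma)\|_{L^2(\omega)}\leq C\|f\|_{L^2(\sigma)}$. A $T1$ theorem
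answers this question by a size condition on the measures and by the action
of $T$ and its adjoint on indicators of cubes. Criteria of this kind go back
to David and Journ\'e \cite{DJ} for Lebesgue measure, and to Sawyer
\cite{SawyerFrac} for positive operators with two weights.

For the Hilbert transform, Nazarov, Treil and Volberg \cite{NTVHilbert}
proved such a theorem under an additional pivotal condition. The
unconditional result is due to Lacey, Sawyer, Shen and Uriarte-Tuero
\cite{DukeI} and Lacey \cite{DukeII}, and to Hyt\"onen \cite{Hytonen} when
the measures share atoms. These proofs derive an energy condition from the
monotonicity of the kernel.

In higher dimensions, energy conditions are a sufficient side condition
\cite{GoodLambda}, but they are not necessary for the Riesz transforms
\cite{SawyerEnergy}. Earlier theorems without such side conditions restrict
the measures. Lacey and Wick \cite{LaceyWick} treated measures of uniformly
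full dimension. Smooth kernels and doubling measures were studied in
\cite{SawyerDoubling,ASU}. The Cauchy transform with one measure on a line
or circle was characterized in \cite{Cauchy}. Sawyer, Shen and
Uriarte-Tuero \cite{CurvePaper} proved the $T1$ theorem for fractional Riesz
transforms when one measure lives on a $C^{1,\delta}$ curve. Li, Shen,
Sawyer and Wick \cite[Theorem~1.3]{Dini} extended it to
$C^{1,\mathrm{Dini}}$ curves.

The general $T1$ conjecture, stated in the introduction of
\cite{CurvePaper}, asserts that the Muckenhoupt and testing conditions
characterize boundedness for all pairs of measures and all elliptic vectors
of standard fractional singular integrals. We prove it for the Riesz
transforms. We also determine exactly how smooth a general kernel must be
for these conditions to be sufficient.

Throughout, $s=n-\alpha$. Cubes are half-open and axis-parallel unless
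stated otherwise. We compute $\dist$ in the maximum norm, and put
\[
 d_Q(y)=\ell(Q)+\dist(y,Q).
\]

\begin{definition}
Write $\kappa=m+\delta$, where $m\geq0$ is an integer and $0<\delta\leq1$.
A kernel $K(x,y)$, $x\neq y$, with values in a Euclidean space has
\emph{smoothness $\kappa$} if
\begin{align*}
 |\nabla_x^jK(x,y)|&\leq C_K|x-y|^{-s-j}, &&0\leq j\leq m,\\
 |\nabla_x^mK(x,y)-\nabla_x^mK(x',y)|
 &\leq C_K|x-x'|^\delta|x-y|^{-s-\kappa}, &&|x-x'|\leq\tfrac12|x-y|,
\end{align*}
and the same bounds hold for $K^*(x,y)=K(y,x)$.
\end{definition}

The kernel $\bfK^{\alpha,n}(x,y)=(y-x)|y-x|^{-s-1}$ of the fractional Riesz
vector $\bfR^{\alpha,n}$ has every smoothness. The standard kernels of
\cite{CurvePaper} have smoothness $1+\delta$.

Fix a smooth function $0\leq\chi\leq1$ which vanishes on $[0,1/2]$ and
equals one on $[1,\infty)$. For $0<\varepsilon<R$, let
\[
 T_{\varepsilon,R}f(x)=\int
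 \chi\Bigl(\frac{|x-y|}{\varepsilon}\Bigr)\chi\Bigl(\frac R{|x-y|}\Bigr)
 K(x,y)f(y)\,d\sigma(y),
\]
with integrand zero on the diagonal. Let $\fN_K$ and $\fT_K$ be the least
constants such that
\[
 \|T_{\varepsilon,R}f\|_{L^2(\omega)}\leq\fN_K\|f\|_{L^2(\sigma)},
 \qquad
 \int_Q|T_{\varepsilon,R}\one_Q|^2\,d\omega\leq\fT_K^2\,\sigma(Q)
\]
for all $f$, $Q$, $\varepsilon$ and $R$. The constant $\fT_K^\dual$ is the
testing constant of $K^*$ with the measures interchanged.

\begin{definition}
Two cubes form an \emph{offset pair} if $\ell(Q)=\ell(Q')$ and
$\ell(Q)\leq\dist(Q,Q')\leq4\ell(Q)$. Put
\begin{align*}
 \Aoff&=\sup_{\text{offset pairs}}\frac{\sigma(Q)\,\omega(Q')}{\ell(Q)^{2s}},\\
 \cA_{2,\kappa}&=\sup_Q\frac{\omega(Q)}{\ell(Q)^s}
 \int_{Q^c}\frac{\ell(Q)^\kappa}{d_Q^{\,s+\kappa}}\,d\sigma
 +\sup_Q\frac{\sigma(Q)}{\ell(Q)^s}
 \int_{Q^c}\frac{\ell(Q)^\kappa}{d_Q^{\,s+\kappa}}\,d\omega .
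\end{align*}
\end{definition}

The constant $\cA_{2,s}$ is comparable to the sum of the two one-tailed
constants with holes in \cite{CurvePaper,Dini}. As in those papers,
$\mathfrak A_2^\alpha$ denotes that sum plus the two punctured constants.
The latter are the suprema of $\ell(Q)^{-2s}\sigma(Q)\omega(Q)$ after the
largest common atom in $Q$ is removed from one of the two factors.

\begin{theorem}\label{thm:main}
Let $n\geq1$ and $0\leq\alpha<n$. For all locally finite positive Borel
measures $\sigma$ and $\omega$ on $\R^n$, with or without common atoms,
\[
 \fN_{\bfR^{\alpha,n}}
 \approx\sqrt{\Aoff}+\fT_{\bfR^{\alpha,n}}+\fT^\dual_{\bfR^{\alpha,n}}
 \approx\sqrt{\mathfrak A_2^\alpha}
 +\fT_{\bfR^{\alpha,n}}+\fT^\dual_{\bfR^{\alpha,n}}.
\]
The constants depend only on $n$, $\alpha$ and $\chi$. The same comparisons
hold with testing over all rotated cubes, and for the tangent-line
truncations of \cite{CurvePaper,Dini}.
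\end{theorem}

Thus the curve, the Poisson tails, the punctured conditions and the rotated
cubes can all be omitted from \cite[Theorem~1.3]{Dini}. Sufficiency is a
special case of the next result.

\begin{theorem}\label{thm:general}
Let $K$ have smoothness $\kappa>0$. For all locally finite positive Borel
measures $\sigma$ and $\omega$,
\[
 \fN_K\leq C_{n,\alpha,\kappa,\chi}
 \bigl(C_K\sqrt{\cA_{2,\kappa}}+\fT_K+\fT_K^\dual\bigr).
\]
If $\kappa\geq n-\alpha$, then $\cA_{2,\kappa}$ may be replaced by
$\mathfrak A_2^\alpha$. If $\kappa>n-\alpha$, it may be replaced by $\Aoff$.
\end{theorem}

The condition $\Aoff<\infty$ is necessary whenever
$|K(x,y)|\geq c|x-y|^{-s}$. Hence the first comparison in
Theorem~\ref{thm:main} also holds for the Cauchy and Beurling transforms.
The threshold $\kappa=n-\alpha$ cannot be lowered.

\begin{theorem}\label{thm:sharp}
Let $0<\kappa<n-\alpha$. There are a vector kernel
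$K=(U,\widetilde\bfK)$ of smoothness $\kappa$, with $U$ scalar and
\begin{equation}\label{eq:elliptic}
 |\widetilde\bfK(x,y)-\bfK^{\alpha,n}(x,y)|
 \leq\frac1{2\sqrt n}|x-y|^{-s},
\end{equation}
and locally finite measures $\sigma,\omega$ on a line, without common atoms,
such that
\[
 \mathfrak A_2^\alpha+\fT_K+\fT_K^\dual<\infty,\qquad \fN_K=\infty.
\]
The testing conditions hold for all rotated cubes, even with integration
over all of $\R^n$.
\end{theorem}

By \eqref{eq:elliptic}, this kernel is elliptic: along each direction, one
component has modulus at least $(2\sqrt n)^{-1}|x-y|^{-s}$. Taking
$1<\kappa<\min\{2,n-\alpha\}$ shows that the general $T1$ conjecture for
standard kernels is false whenever $n-\alpha>1$.

\medskip
\noindent
\textit{Main points of the proof.}
Theorem~\ref{thm:general} is proved in five steps.

\smallskip
\noindent
\textit{1. A dyadic operator.}
The random grids, good cubes and surgery of Nazarov, Treil and Volberg
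\cite{NTVTb,NTVHilbert} reduce the problem to one operator of paraproduct
type. As in \cite{LaceyWick}, surgery replaces a weak boundedness
hypothesis.

\smallskip
\noindent
\textit{2. Regular cubes.}
Roughly, a cube is regular if its $\sigma$-mass controls the Poisson tail
of order $\kappa$. On such a cube, the field generated by the outside mass
is a polynomial of degree less than $\kappa$, up to an error controlled by
the mass of the cube. For doubling measures and large $\kappa$, every cube
has this property, as observed in \cite{SawyerDoubling}.

\smallskip
\noindent
\textit{3. Irregular cubes.}
Along consecutive irregular cubes, the $\sigma$-mass decays quickly. The
Muckenhoupt condition then makes their contributions a Carleson sequence.
We can therefore pass over them and stop only at regular cubes.

\smallskip
\noindent
\textit{4. Induction on the rank.}
For a given polynomial, we add up a power of its normalized energy along
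each branch of the tree. While this sum is bounded, the polynomial can be
removed from the operator at a bounded cost. Once the sum is large, most of
its variance has been used up.

\smallskip
\noindent
\textit{5. Summation.}
The variance of every polynomial thus decays geometrically along the
stopping tree, and the polynomial fields are almost orthogonal. What
remains is an exact paraproduct. Its projections are analogues of the
weighted Alpert projections of \cite{RSW}, and it is bounded by Carleson
embedding, as for the well localized operators of \cite{NTVLocal}.

\smallskip
Section~\ref{sec:2} collects the size estimates. Section~\ref{sec:3} defines
a class of dyadic operators which is stable under the induction.
Sections~\ref{sec:4}--\ref{sec:6} carry out Steps 2--5.
Section~\ref{sec:7} contains Step 1 and proves Theorems~\ref{thm:main} and
\ref{thm:general}. Section~\ref{sec:8} proves Theorem~\ref{thm:sharp}.
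Section~\ref{sec:9} extends the Green-gradient criterion of \cite{Dini} to
arbitrary compactly supported sources.

\section{Muckenhoupt and kernel estimates}\label{sec:2}

Implicit constants depend only on $n,\alpha,\kappa$ and $\chi$. Put
\[
 \gamma=s+\kappa,\qquad \nu=\min\{\kappa,1\}.
\]
For a cube $Q$, define the tailed and punctured masses
\[
 \sigma^*(Q)=\ell(Q)^\gamma\int_{\R^n}d_Q^{-\gamma}\,d\sigma\geq\sigma(Q),
 \qquad
 \omega^\circ(Q)=\inf_{z\in\R^n}\omega(Q\setminus\{z\}).
\]
If $Q_i\subset Q$ are disjoint, then
$\sum_i\omega^\circ(Q_i)\leq\omega^\circ(Q)$. We use this without further
comment.

The first lemma is a version of \cite[Lemma~3.1]{Dini}.

\begin{lemma}\label{lem:annular}
For $t>0$ and $f,g\geq0$,
\[
 \iint_{x\neq y}\frac{t^\nu f(y)g(x)}{(t+|x-y|)^{s+\nu}}
 \,d\sigma(y)\,d\omega(x)
 \lesssim\sqrt{\Aoff}\,\|f\|_{L^2(\sigma)}\|g\|_{L^2(\omega)}.
\]
\end{lemma}

\begin{proof}
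Partition $\R^n$ into a lattice of cubes of side $u$. If
$2u\leq|x-y|_\infty<4u$, the cubes containing $y$ and $x$ form an offset
pair. Each cube has at most $11^n$ such partners. By Cauchy--Schwarz, the
integral of $f(y)g(x)$ over this region is at most
$Cu^s\sqrt{\Aoff}\|f\|\|g\|$. Take $u=2^jt$ and use
$\sum_{j\in\mathbb Z}2^{js}(1+2^j)^{-s-\nu}<\infty$.
\end{proof}

\begin{lemma}\label{lem:A2}
For every cube $Q$,
\begin{equation}\label{eq:punctured}
 \sigma(Q)\omega^\circ(Q)
 \leq\int_Q\omega(Q\setminus\{y\})\,d\sigma(y)
 \lesssim\Aoff\,\ell(Q)^{2s}.
\end{equation}
Moreover, $\Aoff\lesssim\cA_{2,\kappa}$ for all $\kappa>0$,
$\cA_{2,\kappa}\lesssim\mathfrak A_2^\alpha$ for $\kappa\geq s$, and
$\cA_{2,\kappa}\lesssim\Aoff$ for $\kappa>s$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:annular} with $t=\ell(Q)$ to the indicators of disjoint
Borel sets $E,F\subset Q$. This gives
\begin{equation}\label{eq:disjoint}
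 \sigma(E)\omega(F)\lesssim\Aoff\,\ell(Q)^{2s}.
\end{equation}
Divide $Q$ into $2^{jn}$ congruent cubes $S$, and assign each of them to $E$
or $F$ by an independent fair coin. The expectation of the left side of
\eqref{eq:disjoint} is $\frac14\sum_{S\neq S'}\sigma(S)\omega(S')$. Letting
$j\to\infty$ proves \eqref{eq:punctured}.

The next two assertions follow from the definitions, since
$\cA_{2,\kappa}$ decreases in $\kappa$. For $\kappa>s$,
\eqref{eq:disjoint} gives
\[
 \frac{\omega(Q)}{\ell(Q)^s}\int_{Q^c}
 \frac{\ell(Q)^\kappa}{d_Q^{\,\gamma}}\,d\sigma
 \lesssim\sum_{l\geq1}2^{-\gamma l}\,
 \frac{\omega(Q)\,\sigma(2^lQ\setminus Q)}{\ell(Q)^{2s}}
 \lesssim\Aoff\sum_{l\geq1}2^{(s-\kappa)l}.
\]
The other half of $\cA_{2,\kappa}$ is symmetric.
\end{proof}

Write $[u]_J=\sup_{x,x'\in J}|u(x)-u(x')|$. Let $\cP$ be the space of real
polynomials of degree less than $\kappa$.

\begin{lemma}\label{lem:kernel}
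Let $K$ be a real kernel of smoothness $\kappa$, with $C_K\lesssim1$. If $J$
is a cube and $\dist(y,J)>0$, then
\begin{equation}\label{eq:K1}
 [K(\cdot,y)]_J\lesssim\ell(J)^\nu\dist(y,J)^{-s-\nu}.
\end{equation}
Suppose that $\dist(y,Q)\geq\ell(Q)$, and let $q_y\in\cP$ be the Taylor
polynomial of degree $m$ of $K(\cdot,y)$ at the center of $Q$. For every
cube $J\subset Q$,
\begin{equation}\label{eq:K2}
 [K(\cdot,y)-q_y]_J\lesssim
 \Bigl(\frac{\ell(J)}{\ell(Q)}\Bigr)^{\nu}
 \frac{\ell(Q)^\kappa}{d_Q(y)^\gamma}.
\end{equation}
\end{lemma}

\begin{proof}
If $\dist(y,J)\leq2\sqrt n\,\ell(J)$, then \eqref{eq:K1} follows from the
size bound. Otherwise it follows from the H\"older bound when
$\kappa\leq1$, and from the gradient bound when $\kappa>1$. For
$\kappa\leq1$, \eqref{eq:K2} is a consequence of \eqref{eq:K1}. For
$\kappa>1$, Taylor's formula bounds the gradient of $K(\cdot,y)-q_y$ on $Q$
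by $C\ell(Q)^{\kappa-1}d_Q(y)^{-\gamma}$.
\end{proof}

To prove Theorem~\ref{thm:general}, we may treat one real component at a
time and assume $C_K=1$. We fix one truncation $T=T_{\varepsilon,R}$ and
call its kernel $K$ again. It has smoothness $\kappa$ uniformly in
$\varepsilon,R$. We may assume $0<\cA_{2,\kappa}<\infty$, because
Lemma~\ref{lem:annular} gives $T=0$ when $\Aoff=0$. In particular, the
tailed masses are finite. Multiplying $\omega$ by $t$ multiplies both sides
of the desired estimate by $\sqrt t$. By Lemma~\ref{lem:A2}, after dividing
$\omega$ by $C\cA_{2,\kappa}$ we have
\begin{equation}\label{eq:normal}
 \Aoff\leq1,\qquad
 \sigma^*(Q)\,\omega^\circ(Q)\leq\ell(Q)^{2s}\quad\text{for all }Q,
\end{equation}
and the same with the measures interchanged. We keep these conventions
through the proof of Theorem~\ref{thm:general}. The goal is
\begin{equation}\label{eq:goal}
 \|T\|\lesssim1+\fT_K+\fT_K^\dual .
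\end{equation}

\section{Dyadic systems}\label{sec:3}

Put $\tau=\nu/4$ and $\theta=\tau/\gamma$. Fix an integer $r\geq1$ and two
dyadic grids $\cD,\cD'$. A cube $J\in\cD'$ is \emph{good} if
\[
 \dist(J,\partial Q)\geq\ell(J)^\theta\ell(Q)^{1-\theta}
 \quad\text{for all }Q\in\cD\text{ with }\ell(Q)\geq2^r\ell(J).
\]
Fix $Q_0\in\cD$ and a nonempty finite family $\cJ$ of good cubes
$J\subset Q_0$ with $\ell(J)\leq2^{-r}\ell(Q_0)$. Let $\cQ$ be the finite
tree of all $Q\in\cD$ with $Q\subset Q_0$ and
$\ell(Q)\geq\min_{J\in\cJ}\ell(J)$. In Sections~\ref{sec:3}--\ref{sec:6},
the letters $G,I,Q,S$ denote members of $\cQ$. For $k\geq r$, set
\[
 \cJ_k(Q)=\{J\in\cJ:J\subset Q,\ \ell(J)=2^{-k}\ell(Q)\},
 \qquad \cJ(Q)=\bigcup_{k\geq r}\cJ_k(Q).
\]
By goodness, $\cJ(I)$ is the disjoint union of $\cJ_r(I)$ and the families
$\cJ(I')$, where $I'$ runs over the children of $I$.

A segment from $J\in\cJ_k(Q)$ to a point outside $Q$ meets $\partial Q$.
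Therefore
\begin{equation}\label{eq:good}
 \dist(y,J)\geq2^{-\theta k}d_Q(y),\qquad J\in\cJ_k(Q),\quad y\notin Q.
\end{equation}
Since $\theta(s+\nu)\leq\nu/4$, this and \eqref{eq:K1} give
\begin{equation}\label{eq:field}
 [Th]_J\lesssim2^{-3\nu k/4}\,\ell(Q)^{-s}\|h\|_{L^1(\sigma)}
 \quad\text{if }J\in\cJ_k(Q)\text{ and }h=0\text{ on }Q.
\end{equation}

\begin{definition}\label{def:system}
A \emph{system} consists of the following data:
\begin{enumerate}
\item real Hilbert spaces $H_J$, $J\in\cJ$, and linear maps $L_J$ from the
locally bounded Borel functions to $H_J$, such that
\begin{equation}\label{eq:L}
 \|L_Ju\|^2\leq\omega^\circ(J)[u]_J^2;
\end{equation}
\item a subfamily $\cF\subset\cQ$;
\item vectors $c_I\in\bigoplus_{J\in\cJ_r(I)}H_J$, $I\in\cQ$.
\end{enumerate}
Let $H=\bigoplus_{J}H_J$ and $Lu=(L_Ju)_J$. Let $P_Q$ be the projection of
$H$ onto $\bigoplus_{J\in\cJ(Q)}H_J$. Put
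\[
 b_I=\sum_{I'\text{ child of }I}P_{I'}LT\one_{I\setminus I'}
 \quad(I\in\cF),\qquad b_I=0\quad(I\notin\cF),\qquad
 B_Q=\sum_{I\subset Q}(b_I+c_I).
\]
The \emph{testing constant} is the least $\ft\geq1$ such that
$\|B_Q\|^2\leq\ft^2\sigma(Q)$ for all $Q$. We always assume that it is
finite. The \emph{rank} of the system is $\dim L\cP$.
\end{definition}

Let $\av fI$ be the $\sigma$-average of $f$ on $I$, taken to be zero if
$\sigma(I)=0$. In that case $b_I=c_I=0$. For $\cT\subset\cQ$, define
\[
 \Pi_\cT f=\sum_{I\in\cT}\av fI\,(b_I+c_I),\qquad \Pi=\Pi_\cQ .
\]
These are operators from $L^2(\sigma)$ to $H$. In the application, $L_J$ is
the $\omega$-martingale difference on $J$, and $B_Q=P_QLT\one_Q$.

We use two standard martingale inequalities, valid for every measure. The
dyadic maximal operator $M_\sigma$ has norm at most $2$ on $L^2(\sigma)$.
The Carleson embedding theorem states that if $a_I\geq0$ and
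$\sum_{I\subset Q}a_I\leq A\sigma(Q)$ for all $Q$, then
$\sum_Ia_I\av fI^2\leq4A\|f\|_{L^2(\sigma)}^2$.

For $x\in P_QH$, introduce the stronger norm
\[
 \|x\|_Q^2=\sum_{k\geq r}2^{\nu k/2}\sum_{J\in\cJ_k(Q)}\|x_J\|^2 .
\]
Call $\cT\subset\cQ$ \emph{convex} if $I\subset I'\subset I''$ and
$I,I''\in\cT$ imply $I'\in\cT$.

\begin{lemma}\label{lem:basic}
For arbitrary vectors $x^Q\in P_QH$,
\begin{equation}\label{eq:AO}
 \Bigl\|\sum_Qx^Q\Bigr\|^2\lesssim\sum_Q\|x^Q\|_Q^2 .
\end{equation}
For every $I$,
\begin{equation}\label{eq:beta}
 \|b_I\|_I^2\lesssim
 \beta_I:=\frac{\sigma(I)^2\omega^\circ(I)}{\ell(I)^{2s}}
 \leq\frac{\sigma(I)^2}{\sigma^*(I)}\leq\sigma(I).
\end{equation}
If $\cT$ is convex, then for every $Q$,
\begin{equation}\label{eq:convex}
 \Bigl\|\sum_{I\in\cT,\ I\subset Q}(b_I+c_I)\Bigr\|
 \leq2\ft\,\sigma(Q)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
For given $J$ and $k$, at most one $Q$ has $J\in\cJ_k(Q)$. Cauchy--Schwarz
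in $k$, in each coordinate $J$, proves \eqref{eq:AO}.

Apply \eqref{eq:field} on each child of $I$. With \eqref{eq:L}, this gives
$\sum_{J\in\cJ_k(I)}\|(b_I)_J\|^2\lesssim2^{-3\nu k/2}\beta_I$. Summing in
$k$ and using \eqref{eq:normal} proves \eqref{eq:beta}.

For \eqref{eq:convex}, let $S$ run over the maximal members of $\cT$
contained in $Q$. Let $S'$ run over the maximal cubes which lie in some $S$
and do not belong to $\cT$. By convexity, no subcube of an $S'$ belongs to
$\cT$. Thus the sum equals $\sum_SB_S-\sum_{S'}B_{S'}$. Each of these is an
orthogonal sum over disjoint subcubes of $Q$, and has norm at most
$\ft\,\sigma(Q)^{1/2}$.
\end{proof}

\section{Regular and irregular cubes}\label{sec:4}

Put $M=2+2^\gamma/(2^\tau-1)$.

\begin{definition}
A cube $G\in\cQ$ is \emph{regular} if
\[
 \sigma^*(G)\leq M2^{\tau k}\sigma(G)
 \quad\text{for every }k\text{ with }\cJ_k(G)\neq\varnothing .
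\]
Otherwise it is \emph{irregular}.
\end{definition}

The factor $2^{\tau k}$ allows for mass lying just across the boundary of a
large ancestor of $G$. Near such a boundary, all good cubes are much smaller
than $G$.

\begin{lemma}\label{lem:regular}
Let $G$ be regular, and let $|t_I|\leq t$ for all $I\supsetneq G$. There are
$q\in\cP$ and $R\in P_GH$ such that
\[
 P_G\sum_{I\supsetneq G}t_Ib_I=P_GLq+R,
 \qquad \|R\|_G^2\lesssim t^2\sigma(G).
\]
\end{lemma}

\begin{proof}
For $I\supsetneq G$, let $I'$ be the child containing $G$. The sets
$I\setminus I'$ are disjoint. Hence the left side is $P_GLTh$, where
$|h|\leq t\one_{Q_0\setminus G}$. Write $h=h_1+h_2$, where $h_1$ is the
restriction of $h$ to $\{\dist(y,G)<\ell(G)\}$. Then
$\|h_1\|_{L^1(\sigma)}\leq2^\gamma t\,\sigma^*(G)$. Put
$q=\int q_y\,h_2(y)\,d\sigma(y)$, with $q_y$ the Taylor polynomial at the
center of $G$. We use \eqref{eq:field} for $h_1$ and \eqref{eq:K2} for
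$h_2$, and obtain
\[
 [Th-q]_J\lesssim t\,2^{-3\nu k/4}\,\sigma^*(G)\,\ell(G)^{-s},
 \qquad J\in\cJ_k(G).
\]
Let $R=P_GL(Th-q)$. If $\cJ_k(G)\neq\varnothing$, then \eqref{eq:L},
\eqref{eq:normal} and regularity give
\[
 \sum_{J\in\cJ_k(G)}\|R_J\|^2
 \lesssim t^22^{-3\nu k/2}\sigma^*(G)
 \lesssim t^22^{-5\nu k/4}\sigma(G).
\]
Multiply by $2^{\nu k/2}$ and sum in $k$.
\end{proof}

\begin{lemma}\label{lem:packing}
If $\cT$ is a convex family of irregular cubes, then
\[
 \sum_{I\in\cT,\ I\subset Q}\beta_I\lesssim\sigma(Q),\qquad Q\in\cQ.
\]
\end{lemma}

\begin{proof}
Put $\pi(I)=\sigma(I)\ell(I)^{-\gamma}$ and
$p(I)=\sigma^*(I)\ell(I)^{-\gamma}=\int d_I^{-\gamma}\,d\sigma$. Fix
$S\in\cT$. We claim that
\begin{equation}\label{eq:slow}
 \pi(I)\leq2^{2\tau i}p(S)
 \quad\text{if }I\in\cT,\ I\subset S,\ \ell(I)=2^{-i}\ell(S).
\end{equation}
This is clear for $i=0$. Let $i\geq1$, and let
$I=I_0\subset I_1\subset\dots\subset I_i=S$ be the successive ancestors.
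They belong to $\cT$ by convexity. Since $I$ is irregular, there are $k$ and
$J\in\cJ_k(I)$ with $p(I)>M2^{\tau k}\pi(I)$. We have $J\in\cJ_{k+l}(I_l)$,
so \eqref{eq:good} gives
\[
 d_I(y)\geq\dist(y,J)\geq2^{-\theta(k+l)}d_{I_l}(y),\qquad y\notin I_l.
\]
Split the integral defining $p(I)$ over $I$, the sets
$I_l\setminus I_{l-1}$, and $S^c$. Since $\theta\gamma=\tau$,
\[
 M2^{\tau k}\pi(I)<p(I)\leq\pi(I)+2^{\tau k}
 \Bigl(2^\gamma\sum_{l=1}^i2^{\tau l}\pi(I_l)+2^{\tau i}p(S)\Bigr).
\]
By induction, $\pi(I_l)\leq2^{2\tau(i-l)}p(S)$ for $l\geq1$. Hence
\[
 (M-1)\pi(I)\leq\Bigl(\frac{2^\gamma}{2^\tau-1}+1\Bigr)2^{2\tau i}p(S),
\]
which is \eqref{eq:slow}.

Now $\beta_I=\pi(I)^2\ell(I)^{2\kappa}\omega^\circ(I)$ and
$4\tau\leq\kappa$. Thus \eqref{eq:slow} and \eqref{eq:normal} imply
\begin{equation}\label{eq:level}
 \sum_{\substack{I\in\cT,\ I\subset S\\ \ell(I)=2^{-i}\ell(S)}}\beta_I
 \leq2^{-\kappa i}\,\frac{\sigma^*(S)^2\omega^\circ(S)}{\ell(S)^{2s}}
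 \leq2^{-\kappa i}\sigma^*(S).
\end{equation}

It remains to replace $\sigma^*$ by $\sigma$. For $j\geq0$, let $\cT_j$
consist of the cubes $I\in\cT$ with
$2^j\sigma(I)\leq\sigma^*(I)<2^{j+1}\sigma(I)$. These families contain every
$I\in\cT$ with $\beta_I>0$. On $\cT_j$, \eqref{eq:beta} gives
$\beta_I\leq2^{-j}\sigma(I)$. Together with \eqref{eq:level}, this shows
that for $S\in\cT_j$,
\[
 \sum_{I\in\cT_j,\ I\subset S}\beta_I
 \leq\sum_{i\geq0}\min\{2^{-j},2^{j+1-\kappa i}\}\,\sigma(S)
 \lesssim(1+j)2^{-j}\sigma(S).
\]
Sum over the maximal members $S$ of $\cT_j$ contained in $Q$, and then over
$j$.
\end{proof}

\begin{proposition}\label{prop:irregular}
If $\cT$ is a convex family of irregular cubes, then
$\|\Pi_\cT\|\lesssim\ft$.
\end{proposition}

\begin{proof}
By \eqref{eq:AO}, \eqref{eq:beta} and Lemma~\ref{lem:packing}, we have
$\|\sum_{I\in\cT,\,I\subset Q}b_I\|^2\lesssim\sigma(Q)$. The $c_I$ are
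pairwise orthogonal, so \eqref{eq:convex} gives
$\sum_{I\in\cT,\,I\subset Q}\|c_I\|^2\lesssim\ft^2\sigma(Q)$. By
\eqref{eq:AO} and Carleson embedding,
\[
 \|\Pi_\cT f\|^2\lesssim\sum_{I\in\cT}(\beta_I+\|c_I\|^2)\av fI^2
 \lesssim\ft^2\|f\|_{L^2(\sigma)}^2.\qedhere
\]
\end{proof}

\section{Reduction of the rank}\label{sec:5}

By \eqref{eq:L}, the map $L$ annihilates constants. If $\kappa\leq1$, every
system therefore has rank zero. In this section, $\kappa>1$ and $\nu=1$.

A family of subcubes of $G$ is \emph{ancestral} if, with each member $I$, it
contains all cubes between $I$ and $G$. The difference of two ancestral
families is convex.

\begin{proposition}\label{prop:rank}
Let $G\in\cQ$, and let $e\in\cP$ satisfy $Le\neq0$. There is an ancestral
family $\cT(G,e)$ of subcubes of $G$ with the following properties.
\begin{enumerate}
\item If $Q_i\subset G$ are disjoint and do not belong to $\cT(G,e)$, then
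\[
 \sum_i\|P_{Q_i}Le\|^2\leq\frac1{4\dim\cP}\|P_GLe\|^2 .
\]
\item For every convex $\cT\subset\cT(G,e)$, there is a system of strictly
smaller rank, with testing constant at most $C\ft$, whose operator $\Pi'$
satisfies $\|\Pi_\cT-2\Pi'\|\lesssim1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cN=\cP\cap\ker L$. For any cube $J$, put
$|e|_J=\min_{q\in\cN}[e+q]_J$. This is positive, because $\cN$ contains the
constants and $e\notin\cN$. If $J\subset Q$ and $\ell(J)=2^{-k}\ell(Q)$,
equivalence of norms on polynomials modulo constants gives
$2^{-\kappa k}[q]_Q\lesssim[q]_J\lesssim2^{-k}[q]_Q$ for all $q\in\cP$.
Taking minima over $e+\cN$, and using \eqref{eq:L}, we get
\begin{equation}\label{eq:quotient}
 2^{-\kappa k}|e|_Q\lesssim|e|_J\lesssim2^{-k}|e|_Q,
 \qquad
 \|L_Je\|^2\leq\omega^\circ(J)|e|_J^2 .
\end{equation}
The constants do not depend on $e$ or $\cN$. Define
\[
 V_Q^k=\sum_{J\in\cJ_k(Q)}\|L_Je\|^2,\qquad
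 V_Q=\sum_{k\geq r}V_Q^k=\|P_QLe\|^2,\qquad
 \rho_Q=\frac{V_Q}{\omega^\circ(Q)|e|_Q^2},
\]
with $\rho_Q=0$ if $V_Q=0$. Put $\eta=1/(4\kappa)$.

\smallskip
\noindent\emph{Step 1: the stopping rule.}
By \eqref{eq:quotient}, $V_Q^k\leq C_14^{-k}\omega^\circ(Q)|e|_Q^2$. Hence
the indices $k$ with $2^{-k}\leq\rho_Q/(2C_1)$ contribute at most $V_Q/2$ to
$V_Q$. For the other indices, $\rho_Q<2C_12^{-k}$. Therefore
$\rho_Q^\eta V_Q\lesssim\sum_k2^{-\eta k}V_Q^k$. For fixed $k$, we have
$\sum_{Q\subset G}V_Q^k\leq V_G$. It follows that
\[
 \sum_{Q\subset G}\rho_Q^\eta V_Q\leq C_2V_G .
\]
Put $C_3=4C_2\dim\cP$ and
\[
 \cT(G,e)=\Bigl\{Q\subset G:\sum_{Q\subset I\subset G}\rho_I^\eta\leq C_3\Bigr\}.
\]
This family is ancestral. For cubes $Q_i$ as in the first assertion,
\[
 C_3\sum_iV_{Q_i}
 \leq\sum_{I\subset G}\rho_I^\eta\sum_{i:\,Q_i\subset I}V_{Q_i}
 \leq\sum_{I\subset G}\rho_I^\eta V_I\leq C_2V_G .
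\]
This proves that assertion. The definition also gives
\begin{equation}\label{eq:overlap}
 \sum_{I\in\cT(G,e)}\rho_I^\eta\one_I\leq C_3 .
\end{equation}

\smallskip
\noindent\emph{Step 2: the new system.}
On $\R e+\cN$, the functional $te+q\mapsto t$ is dominated by the seminorm
$[\,\cdot\,]_J/|e|_J$. By Hahn--Banach, it extends to a linear functional
$\phi_J$ on the locally bounded Borel functions, with
$|\phi_J(u)|\leq[u]_J/|e|_J$. Define
\[
 L_J'u=\tfrac12\bigl(L_Ju-\phi_J(u)L_Je\bigr),\qquad
 \cF'=\cF\cap\cT,\qquad
 c_I'=\begin{cases}\frac12c_I,&I\in\cT,\\0,&I\notin\cT.\end{cases}
\]
By \eqref{eq:quotient}, $L_J'$ satisfies \eqref{eq:L}. The map $L'$
annihilates both $\cN$ and $e$, so the rank has decreased.

Let $b_I'$ be the vectors of the new system. For $I\in\cT$, put
$z_I=b_I-2b_I'$. A nonzero coordinate of $z_I$ has the form
$\phi_J(T\one_{I\setminus I'})L_Je$, where $I'$ is a child of $I$ and
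$J\in\cJ(I')$. The two parts of \eqref{eq:quotient} give
\[
 \sum_{J\in\cJ_k(I)}\frac{\|L_Je\|^2}{|e|_J^2}
 \lesssim\omega^\circ(I)\min\{1,4^{\kappa k}\rho_I\}
 \leq\omega^\circ(I)\,2^{k/2}\rho_I^\eta .
\]
By \eqref{eq:field} and \eqref{eq:beta},
\[
 \|z_I\|_I^2\lesssim\sum_k2^{k/2}\,2^{-3k/2}\,2^{k/2}\rho_I^\eta\beta_I
 \lesssim\rho_I^\eta\sigma(I).
\]
Now \eqref{eq:AO}, Jensen's inequality and \eqref{eq:overlap} yield
\[
 \|\Pi_\cT f-2\Pi'f\|^2=\Bigl\|\sum_{I\in\cT}\av fIz_I\Bigr\|^2
 \lesssim\sum_{I\in\cT}\rho_I^\eta\int_If^2\,d\sigma
 \lesssim\|f\|_{L^2(\sigma)}^2 .
\]
In the same way, $\|\sum_{I\in\cT,\,I\subset Q}z_I\|^2\lesssim\sigma(Q)$.
Together with \eqref{eq:convex}, this bounds the new testing constant by
$C\ft$.
\end{proof}

\section{Testing for dyadic systems}\label{sec:6}

\begin{proposition}\label{prop:system}
Every system satisfies $\|\Pi\|\lesssim\ft$.
\end{proposition}

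\begin{proof}
We use induction on the rank, which is less than $\dim\cP$. Assume the
result for all systems of smaller rank. For rank zero, this assumption is
empty and is not used.

\smallskip
\noindent\emph{Step 1: the stopping tree.}
Given $G$, choose $e_1,\dots,e_d\in\cP$ such that the vectors $P_GLe_i$ form
an orthonormal basis of $P_GL\cP$. The case $d=0$ is allowed. Let $\ch(G)$
consist of the maximal cubes among those regular $G'\subsetneq G$ which
belong to none of the families $\cT(G,e_i)$. Starting from $Q_0$ and
iterating, we obtain a tree $\cG$. All its members, except possibly $Q_0$,
are regular. For $G\in\cG$, let $\cC_G$ be the family of subcubes of $G$
contained in no member of $\ch(G)$. These families partition $\cQ$.

The families $\{G\}$ and $\cT(G,e_i)$ are ancestral and lie in the ancestral
family $\cC_G$. Taking successive differences, we partition $\cC_G$ into
$\{G\}$, convex families $\cT_i\subset\cT(G,e_i)$ for $1\leq i\leq d$, and a
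convex remainder. The remainder contains no regular cube, by the definition
of $\ch(G)$. We apply \eqref{eq:convex} to $\{G\}$,
Proposition~\ref{prop:rank}(2) and the induction hypothesis to each $\cT_i$,
and Proposition~\ref{prop:irregular} to the remainder. This gives
\begin{equation}\label{eq:corona}
 \|\Pi_{\cC_G}\|\lesssim\ft .
\end{equation}

\smallskip
\noindent\emph{Step 2: almost orthogonality of polynomials.}
Let $q\in\cP$, and write $P_GLq=\sum_it_iP_GLe_i$. Cauchy--Schwarz and
Proposition~\ref{prop:rank}(1) give
\[
 \sum_{G'\in\ch(G)}\|P_{G'}Lq\|^2
 \leq\Bigl(\sum_it_i^2\Bigr)\sum_i\sum_{G'\in\ch(G)}\|P_{G'}Le_i\|^2
 \leq\frac14\|P_GLq\|^2 .
\]
The projections $\Theta_G=P_G-\sum_{G'\in\ch(G)}P_{G'}$ are mutually
orthogonal. Let $\ch^j(G)$ denote the $j$-th generation of $\cG$ below $G$.
For arbitrary $q_G\in\cP$, we obtain
\begin{equation}\label{eq:polyAO}
\begin{split}
 \Bigl\|\sum_{G\in\cG}P_GLq_G\Bigr\|
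 &\leq\sum_{j\geq0}\Bigl(\sum_{G\in\cG}\sum_{G'\in\ch^j(G)}
 \|\Theta_{G'}Lq_G\|^2\Bigr)^{1/2}\\
 &\leq2\Bigl(\sum_{G\in\cG}\|P_GLq_G\|^2\Bigr)^{1/2}.
\end{split}
\end{equation}

\smallskip
\noindent\emph{Step 3: decomposition of $f$.}
Let $D_Gf$ equal $\av f{G'}-\av fG$ on each $G'\in\ch(G)$, equal $f-\av fG$
on the rest of $G$, and vanish outside $G$. Put $\delta_{Q_0}=\av f{Q_0}$,
and $\delta_{G'}=\av f{G'}-\av fG$ for $G'\in\ch(G)$. Martingale
orthogonality gives
\begin{equation}\label{eq:martingale}
 \sum_{G\in\cG}\|D_Gf\|^2\leq\|f\|^2,\qquad
 \sum_{G\in\cG}\delta_G^2\,\sigma(G)\leq\|f\|^2 .
\end{equation}
If $I\in\cC_G$ and $\sigma(I)>0$, then $\av{D_Gf}I=\av fI-\av fG$. Also,
$\sum_{I\in\cC_G}(b_I+c_I)=B_G-\sum_{G'\in\ch(G)}B_{G'}$. Summation by parts
therefore gives
\begin{equation}\label{eq:split}
 \Pi f=\sum_{G\in\cG}Y_G+\sum_{G\in\cG}\delta_GB_G,
 \qquad Y_G=\Pi_{\cC_G}D_Gf .
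\end{equation}

\smallskip
\noindent\emph{Step 4: the first sum.}
By \eqref{eq:corona}, $\|Y_G\|\lesssim\ft\|D_Gf\|$. For $G'\in\ch(G)$,
\[
 P_{G'}Y_G=P_{G'}\sum_{G'\subsetneq I\subset G}\av{D_Gf}I\,b_I .
\]
The coefficients are bounded by $\inf_{G'}M_\sigma D_Gf$. By
Lemma~\ref{lem:regular}, $P_{G'}Y_G=P_{G'}Lq_{G'}+R_{G'}$, where
\[
 \sum_{G'\in\ch(G)}\|R_{G'}\|_{G'}^2
 \lesssim\|M_\sigma D_Gf\|^2\lesssim\|D_Gf\|^2 .
\]
The triangle inequality then gives
$\sum_{G'\in\ch(G)}\|P_{G'}Lq_{G'}\|^2\lesssim\ft^2\|D_Gf\|^2$. We have
\[
 \sum_{G\in\cG}Y_G=\sum_{G\in\cG}\Theta_GY_G
 +\sum_{G'\in\cG\setminus\{Q_0\}}P_{G'}Lq_{G'}
 +\sum_{G'\in\cG\setminus\{Q_0\}}R_{G'} .
\]
Apply orthogonality, \eqref{eq:polyAO} and \eqref{eq:AO} to the three sums,
respectively. By \eqref{eq:martingale}, each has norm at most $C\ft\|f\|$.

\smallskip
\noindent\emph{Step 5: the second sum.}
We have $P_GB_{Q_0}=B_G+P_G\sum_{I\supsetneq G}b_I$. By
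Lemma~\ref{lem:regular}, there are $q_G'\in\cP$ and $R_G'\in P_GH$ with
\[
 B_G+R_G'=P_G(B_{Q_0}-Lq_G'),\qquad \|R_G'\|_G^2\lesssim\sigma(G).
\]
For $G=Q_0$, take both to be zero. Let $P_G^\perp$ be the orthogonal
projection onto $P_GH\cap(L\cP)^\perp$. This space is the orthogonal
complement of $P_GL\cP$ in $P_GH$. Hence, for some $q_G''\in\cP$,
\begin{equation}\label{eq:BG}
 B_G+R_G'=P_G^\perp B_{Q_0}+P_GLq_G'',\qquad
 \|P_G^\perp B_{Q_0}\|^2+\|P_GLq_G''\|^2\lesssim\ft^2\sigma(G).
\end{equation}
By \eqref{eq:AO}, \eqref{eq:polyAO} and \eqref{eq:martingale}, the sums
$\sum_G\delta_GR_G'$ and $\sum_G\delta_GP_GLq_G''$ have norm at most
$C\ft\|f\|$.

The projections $P_G^\perp$ increase with $G$, and are orthogonal for
disjoint cubes. Thus the vectors
$w_G=(P_G^\perp-\sum_{G'\in\ch(G)}P_{G'}^\perp)B_{Q_0}$ are pairwise
orthogonal, and
\[
 \sum_{G\in\cG}\delta_GP_G^\perp B_{Q_0}=\sum_{G\in\cG}\av fG\,w_G,\qquad
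 \sum_{G'\in\cG,\ G'\subset G}\|w_{G'}\|^2=\|P_G^\perp B_{Q_0}\|^2 .
\]
By \eqref{eq:BG} and Carleson embedding, the first of these sums also has
norm at most $C\ft\|f\|$. Both terms of \eqref{eq:split} are now bounded,
and the induction is complete.
\end{proof}

\section{Proof of the main theorems}\label{sec:7}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:A2}, it suffices to prove \eqref{eq:goal}. The truncated
kernel is bounded and vanishes on the diagonal and for $|x-y|\geq2R$. Hence
$\|T\|<\infty$, by Lemma~\ref{lem:annular}.

\medskip
\noindent\emph{Step 1: random grids.}
Let $f\in L^2(\sigma)$ and $g\in L^2(\omega)$ be real functions of norm at
most one, supported in a cube $Q^*$. Subtracting their averages on $Q^*$
changes $\langle Tf,g\rangle_\omega$ by at most $\fT_K+\fT_K^\dual$. We may
therefore assume $\int f\,d\sigma=\int g\,d\omega=0$.

Let $\cD$ be the grid whose cubes of side $2^i$ are the standard ones
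translated by $\sum_{l<i}2^l\xi_l$, where the $\xi_l\in\{0,1\}^n$ are
independent and uniform. At each scale this is a uniformly distributed
translate of the standard lattice. Let $\cD'$ be an independent copy. Almost
surely, $Q^*$ lies in a single cube of each grid. Thus
$f=\sum_{I\in\cD}\Delta_I^\sigma f$ and
$g=\sum_{J\in\cD'}\Delta_J^\omega g$, where $\Delta$ denotes the usual
martingale difference.

Define goodness in $\cD$ relative to $\cD'$ by symmetry. A fixed cube is bad
with probability at most $C\sum_{k\geq r}2^{-\theta k}\lesssim2^{-\theta r}$.
Let $\widetilde f_i$ be the sum of $\Delta_I^\sigma f$ over all $I$ of side
$2^i$, and let $f_i$ be the sum over the good ones. Define $\widetilde g_j$
and $g_j$ in the same way. Then $|f_i|\leq|\widetilde f_i|$ and
$|g_j|\leq|\widetilde g_j|$. Independence and orthogonality give
\begin{equation}\label{eq:goodbad}
 |\langle Tf,g\rangle_\omega|\leq
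 \mathbb E\Bigl|\Bigl\langle T\sum_if_i,\sum_jg_j\Bigr\rangle_\omega\Bigr|
 +C2^{-\theta r/2}\|T\| .
\end{equation}
For fixed grids, $f_i$ and $g_j$ vanish for large $i,j$. Since $T$ is
bounded, it is enough to estimate the sums over $i,j\geq-N$, uniformly in
$N$.

\medskip
\noindent\emph{Step 2: separated terms.}
Suppose that for each good $J$ of side $2^j$ we are given a Borel set $E_J$
with $\dist(E_J,J)\geq t\geq2^j$. The mean-zero property of
$\Delta_J^\omega g$, \eqref{eq:K1} and Lemma~\ref{lem:annular} give
\begin{equation}\label{eq:separated}
\begin{split}
 \sum_J|\langle T(f_i\one_{E_J}),\Delta_J^\omega g\rangle_\omega|
 &\lesssim\iint_{|x-y|\geq t}
 \frac{2^{j\nu}|f_i(y)||g_j(x)|}{|x-y|^{s+\nu}}\,d\sigma(y)\,d\omega(x)\\
 &\lesssim(2^j/t)^\nu\|f_i\|\|g_j\| .
\end{split}
\end{equation}

\medskip
\noindent\emph{Step 3: different scales.}
Let $i>j+r$. A good cube $J$ of side $2^j$ lies in a cube $Q\in\cD$ of side
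$2^{i-1}$. Split $f_i=f_i\one_Q+f_i\one_{Q^c}$. By goodness and
\eqref{eq:separated}, the second parts contribute at most
\[
 C\sum_{i>j+r}2^{-\nu(1-\theta)(i-j)}\|f_i\|\|g_j\|\lesssim1 .
\]

For the first parts, choose $Q_0\in\cD$ containing $Q^*$. Let $\cJ$ consist
of the good $J\subset Q_0$ with $2^{-N}\leq\ell(J)\leq2^{-r}\ell(Q_0)$. If
$\cJ$ is empty, there is nothing to estimate. Otherwise consider the system
\[
 H_J=\Delta_J^\omega L^2(\omega),\qquad L_J=\Delta_J^\omega,\qquad
 \cF=\cQ,\qquad c_I=\sum_{J\in\cJ_r(I)}\Delta_J^\omega T\one_I .
\]
Condition \eqref{eq:L} holds because, for every $z\in J$,
\[
 \|\Delta_J^\omega u\|^2\leq\int_J|u-u(z)|^2\,d\omega
 \leq\omega(J\setminus\{z\})[u]_J^2 .
\]
Telescoping gives $B_Q=\sum_{J\in\cJ(Q)}\Delta_J^\omega T\one_Q$, so
$\ft\leq1+\fT_K$. Put $F=\sum_{i\geq-N}f_i$. This function is supported in
$Q_0$ and has mean zero. On a cube $Q$ of side $2^{i-1}$ with parent
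$\widehat Q$, we have $f_i=\av FQ-\av F{\widehat Q}$ almost everywhere with
respect to $\sigma$. The first parts therefore add up to
\[
 \sum_{Q\in\cQ,\ Q\neq Q_0}\bigl(\av FQ-\av F{\widehat Q}\bigr)
 \langle B_Q,g\rangle_\omega=\langle\Pi F,g\rangle_\omega .
\]
By Proposition~\ref{prop:system}, this is $O(1+\fT_K)$. By symmetry, the
terms with $j>i+r$ contribute $O(1+\fT_K^\dual)$.

\medskip
\noindent\emph{Step 4: comparable scales.}
Let $|i-j|\leq r$, and fix $0<\lambda<1/4$. By \eqref{eq:separated},
\[
 \langle Tf_i,g_j\rangle_\omega
 =\sum_{J\in\cD',\ \ell(J)=2^j}\langle T(f_i\one_{3J}),g_j\one_J\rangle_\omega
 +O(\|f_i\|\|g_j\|).
\]
Take an auxiliary lattice of cubes $S$ of side $\lambda2^j$. Let $W$ be the
set of points within distance $\lambda^22^j$ of their boundaries. Averaging
over translates, we can choose the lattice so that
$\|g_j\one_W\|^2\leq2n\lambda\|g_j\|^2$. The bilinear form
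\[
 \mathsf E(u,v)=\sum_J\langle T(u\one_{3J}),v\one_J\rangle_\omega
 -\sum_S\langle T(u\one_S),v\one_S\rangle_\omega
\]
has norm at most $C\|T\|$. For $x\in J\cap S$, its kernel is
$K(x,y)\one_{3J\setminus S}(y)$. If also $x\notin W$, this vanishes unless
$\lambda^22^j\leq|x-y|\leq C2^j$. Splitting
$g_j=g_j\one_W+g_j\one_{W^c}$ and using Lemma~\ref{lem:annular}, we get
\[
 |\mathsf E(f_i,g_j)|\lesssim
 \bigl(\sqrt\lambda\,\|T\|+\lambda^{-2s}\bigr)\|f_i\|\|g_j\| .
\]

It remains to estimate $\sum_S\langle T(f_i\one_S),g_j\one_S\rangle_\omega$.
The cubes on which both functions are constant contribute at most
$\fT_K\|f_i\|\|g_j\|$. Let $X_{ij}$ be the set of points within distance
$\lambda2^j$ of the boundary of a cube of $\cD$ of side $2^{i-1}$. Define
$X_j'$ in the same way from the cubes of $\cD'$ of side $2^{j-1}$. Every
other $S$ lies in $X_{ij}$ or in $X_j'$. These cubes contribute at most
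\[
 \|T\|\bigl(\|\widetilde f_i\|\,\|\widetilde g_j\one_{X_{ij}}\|
 +\|\widetilde f_i\one_{X_j'}\|\,\|\widetilde g_j\|\bigr).
\]
The set $X_{ij}$ is independent of $\widetilde g_j$, and $X_j'$ is
independent of $\widetilde f_i$. Each contains a given point with
probability at most $C2^r\lambda$. By Cauchy--Schwarz, the sum of the last
display over $|i-j|\leq r$ has expectation at most
$C_r\sqrt\lambda\,\|T\|$.

\medskip
\noindent\emph{Step 5: absorption.}
Insert these bounds in \eqref{eq:goodbad} and take the supremum over $f,g$.
We obtain
\[
 \|T\|\leq C_{r,\lambda}\bigl(1+\fT_K+\fT_K^\dual\bigr)
 +\bigl(C2^{-\theta r/2}+C_r\sqrt\lambda\bigr)\|T\| .
\]
Choose first $r$ and then $\lambda$ so that the last coefficient is at most
$1/2$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:general} with $\kappa=n+1$ gives both upper bounds for the
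norm. The testing constants, also over rotated cubes, are at most
$\sqrt n\,\fN_{\bfR^{\alpha,n}}$.

We prove necessity of the offset condition for any kernel of positive
smoothness with $|K(x,y)|\geq c|x-y|^{-s}$. Given an offset pair $Q,Q'$,
choose a truncation whose cutoff equals one on $Q'\times Q$. Divide both
cubes into a bounded number of congruent subcubes $S,S'$, so small that on
each $S'\times S$ the kernel differs from one of its values by at most half
the length of that value. Then
$|T_{\varepsilon,R}\one_S|\gtrsim\sigma(S)\ell(Q)^{-s}$ on $S'$, and so
$\sigma(S)\omega(S')\lesssim\fN_K^2\ell(Q)^{2s}$. Summing gives
$\Aoff\lesssim\fN_K^2$, with a constant depending also on $c$ and $C_K$.
The estimate $\mathfrak A_2^\alpha\lesssim\fN_{\bfR^{\alpha,n}}^2$ is known
for all pairs of locally finite measures; see
\cite[Theorem~5(2)]{CurvePaper} and \cite[Section~7]{Dini}.

Finally, the tangent-line and smooth truncations of the Riesz kernel differ
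by at most
\[
 C\varepsilon^{-s}\one_{\{0<|x-y|<\varepsilon\}}
 +CR^{-s}\one_{\{R<|x-y|<CR\}};
\]
see the proof of \cite[Lemma~3.3]{Dini}. By Lemma~\ref{lem:annular}, passing
from one to the other changes the norm and the testing constants by
$O(\sqrt{\Aoff})$. The proof of necessity of $\Aoff$ applies to both
truncations. This proves the last assertion.
\end{proof}

\section{Kernels of low smoothness}\label{sec:8}

We prove Theorem~\ref{thm:sharp}. Let $0<\kappa<s$, and keep
$\gamma=s+\kappa$. A mass $4^{\gamma l}$ at distance $4^l$ from a cluster
adds only $4^{(\kappa-s)l}$ to the tail in $\cA_{2,s}$. Through a kernel of
smoothness $\kappa$, however, it can generate any smooth field of unit size
on the cluster. Many such masses can therefore generate an arbitrary field.
We use this to reverse the sign of the field $N$ times.

\subsection{The construction}

Identify $\R$ with the first coordinate axis. Write
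$\bfK^{\alpha,n}=(K_1,\dots,K_n)$. Fix $\psi\in C_c^\infty(B(0,1))$ with
$0\leq\psi\leq1$ and $\psi=1$ on $B(0,1/2)$. Fix also a small constant
$0<c<1/100$, depending only on $n$ and $s$.

A \emph{configuration} consists of measures $\sigma,\omega$ with disjoint
finite supports in $\R$, a function $0\leq v\in C_c^\infty(\R^n)$, and
kernels $U,F\in C_c^\infty(\R^n\times\R^n)$. It \emph{lies in} a ball $B$ if
$\sigma,\omega,v$ are supported in $B$ and $U,F$ in $B\times B$. A
\emph{copy} is obtained as follows, for some $a,b>0$. Push both measures
forward under $x\mapsto bx$, multiply $\sigma$ by $a$ and $\omega$ by
$b^{2s}/a$, replace $v$ by $ab^{-s}v(x/b)$, and replace $U$ by
$b^{-s}U(x/b,y/b)$, and likewise $F$. Then translate along $\R$. This
operation preserves kernel constants and operator norms.

Let $X_0$ be the configuration
\[
 \omega=\delta_0,\qquad\sigma=\delta_4,\qquad v=\psi,\qquad
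 U(x,y)=\psi(x)\psi(y-4),\qquad F=0 .
\]
Let $Y_0$ consist of one $\sigma$-atom and nothing else.

At stage $j\geq1$, take a copy $X$ of $X_{j-1}$ which lies in $B(0,c)$, has
$\omega$-mass $4^{-j}$, and has $\sigma$-mass at most one. Let $v_X$ be its
function, and choose a positive integer $p\geq\|v_X\|_{C^{m+1}}$. For
$1\leq|l|\leq p$, put
\[
 y_l=\operatorname{sgn}(l)\,4^{|l|},\qquad \mu_l=4^{\gamma|l|}.
\]
For $t\geq1$, define $Y_t$ as the sum of $X$ and $2p$ copies of $Y_{t-1}$,
where the $l$-th copy lies in $B(y_l,c)$ and has $\sigma$-mass $\mu_l$. To
the kernels $U$ and $F$ of this sum we add, respectively, the pieces
\begin{align}
 &\frac{(-1)^j}{p\,\mu_l}\,v_X(x)\,\psi(y-y_l),\label{eq:Upiece}\\
 &\psi\Bigl(\frac{x}{2c|y_l|}\Bigr)\psi\Bigl(\frac{y-y_l}{2c|y_l|}\Bigr)
 \bigl(K_1(0,y_l)-K_1(x,y)\bigr),\label{eq:Fpiece}
\end{align}
for $1\leq|l|\leq p$. The second piece makes $K_1+F$ constant on
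$B(0,c)\times B(y_l,c)$. Flattened kernels were used for a related purpose
in \cite{Flat}.

Shrinking a copy with fixed $\sigma$-mass makes its $\omega$-mass tend to
zero. We choose the $2p$ copies one after another, so small that:
\begin{enumerate}
\item[(a)] the masses of any two $\omega$-atoms of $Y_t$ differ by a factor
of at least $4$;
\item[(b)] the integral of $|x-y|^{-2s}\,d\sigma(y)\,d\omega(x)$ over the
pairs with $x$ in one of the $2p$ copies and $y$ outside that copy is at
most $4^{-j-t}$.
\end{enumerate}
The proportion $\pi_j>0$ of the $\sigma$-mass of $Y_t$ carried by $X$ does
not depend on $t$. Set $X_j=Y_t$, where $t$ is so large that
$(1-\pi_j)^t\leq4^{-j}$.

Finally, place translates of $X_1,X_2,\dots$ in disjoint balls tending to
infinity along $\R$. Place them so far apart that $|x-y|^{-2s}$ is
integrable over all pairs of an $\omega$-atom and a $\sigma$-atom from
different balls. Let $\sigma,\omega,v,U,F$ now denote the sums, and put
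\[
 \widetilde\bfK=(K_1+F,K_2,\dots,K_n).
\]

The construction organizes the atoms of $X_N$ into a tree. An internal node
$I$ is a copy of some $Y_t$, $t\geq1$, from some stage $j=j(I)$. Its
children are $I^0$, which is a copy of $X_{j-1}$, and the copies $I^l$ of
$Y_{t-1}$. The leaves are copies of $X_0$ or $Y_0$. Put
\[
 \Lambda_If=\frac1{2p}\sum_{1\leq|l|\leq p}\av f{I^l}.
\]
Each $\omega$-atom $x$ shares its leaf with one $\sigma$-atom $\bar x$. For
each $1\leq j\leq N$, exactly one node $I_j$ of stage $j$ has $x\in I_j^0$,
and $I_1\subset\dots\subset I_N$. Writing $U$ also for the operator, we have
\begin{equation}\label{eq:U}
 Uf(x)=v(x)\Bigl(f(\bar x)+2\sum_{j=1}^N(-1)^j\Lambda_{I_j}f\Bigr),
 \qquad v(x)^2\,\omega(\{x\})=\sigma(\{\bar x\}).
\end{equation}
Both identities are preserved under taking copies. The atoms $\bar x$ carry
a proportion at least $\prod_j(1-4^{-j})\geq1/2$ of $\sigma(X_N)$.

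\subsection{The estimates}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
\emph{Step 1: smoothness.}
The piece \eqref{eq:Upiece} is supported where
$|y_l|/2\leq|x-y|\leq2|y_l|$. Its derivatives of order at most $m+1$ are
$O(|y_l|^{-s-\kappa})$, by the choice of $p$. Since $|y_l|\geq1$, it has
smoothness $\kappa$ with a uniform constant. The same is true of
\eqref{eq:Fpiece}, which is moreover bounded by $Cc|x-y|^{-s}$. The pieces
of $U$ have pairwise disjoint supports, and so do those of $F$. Hence $U$
and $F$ have smoothness $\kappa$, and \eqref{eq:elliptic} holds if $c$ is
small.

\medskip
\noindent\emph{Step 2: boundedness of $\widetilde\bfK$.}
The components $K_2,\dots,K_n$ vanish on $\R\times\R$. The part of $K_1+F$
between different $X_N$ is Hilbert--Schmidt. Within $X_N$, group the pairs
$(x,y)$ by the smallest node $I$ containing both. The leaves give a bounded
diagonal operator. For fixed $(j,t)$, the corresponding nodes are disjoint.
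By (b), the pairs with $x\notin I^0$ therefore give an operator of norm at
most $C\sum_{j,t}2^{-j-t}$.

For the pairs with $x\in I^0$, use the coordinates in which $Y_t$ was
defined. The corresponding operator sends $f$ to
\[
 \one_{I^0}\sum_{l=1}^p4^{-sl}\mu_l\bigl(\av f{I^l}-\av f{I^{-l}}\bigr).
\]
Since $\sum_{l\geq1}4^{-2sl}\mu_l\lesssim1$, the square of the
$L^2(\omega)$ norm of this function is at most
\[
 C4^{-j}\sum_l\sigma(I^l)\bigl|\av f{I^l}-\av fI\bigr|^2 .
\]
For fixed $j$, the sets $I^0$ are disjoint. By martingale orthogonality,
stage $j$ contributes an operator of norm at most $C2^{-j}$. Thus the
untruncated kernel $K_1+F$ defines a bounded operator.

The cutoff in $T_{\varepsilon,R}$ equals $\int e^{i\xi\cdot(x-y)}\,d\mu(\xi)$
for a measure $\mu$ of total variation $O(1)$. Indeed, $1-\chi(|z|)$ and
$\chi(1/|z|)$ are smooth and compactly supported. As in \cite{LiawTreil},
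the truncations of a bounded operator are therefore uniformly bounded. In
particular, $\widetilde\bfK$ satisfies all the testing conditions.

\medskip
\noindent\emph{Step 3: the Muckenhoupt conditions.}
On $\R\times\R$, the kernel $K_1+F$ has the sign of $y-x$ and modulus at
least $\frac12|x-y|^{-s}$. A cube $Q$, rotated or not, meets $\R$ in an
interval. Let $E$ be a finite set of $\sigma$-atoms on one side of this
interval. The image of $\one_Ed_Q^{-s}$ has modulus at least
$C^{-1}\int_Ed_Q^{-2s}\,d\sigma$ on $Q\cap\R$. Step 2 gives
$\omega(Q)\int_Ed_Q^{-2s}\,d\sigma\lesssim1$. The same argument applies to
the adjoint. Hence $\cA_{2,s}<\infty$. There are no common atoms, so
\eqref{eq:punctured} gives $\sigma(Q)\omega(Q)\lesssim\ell(Q)^{2s}$. Thus
$\mathfrak A_2^\alpha<\infty$.

\medskip
\noindent\emph{Step 4: testing for $U$.}
The operator $U$ acts on each $X_N$ separately, so it suffices to prove
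bounds on $X_N$ which are uniform in $N$. For a chain $\cC$ of internal
nodes, put
\[
 S_\cC f=\sum_{I\in\cC}\one_{I^0}\,\Lambda_I|f| .
\]
Every child carries at most half the $\sigma$-mass of its parent. The masses
of the children of the members of $\cC$ therefore form a Carleson sequence
with constant $3$. Also, $\sigma(I^0)\leq\sigma(I^l)$ for all $l$.
Cauchy--Schwarz and Carleson embedding give
\[
 \int|g|\,S_\cC f\,d\sigma
 \leq\Bigl(\sum_{I\in\cC}\sigma(I^0)\av{|g|}{I^0}^2\Bigr)^{1/2}
 \Bigl(\sum_{I\in\cC}\sum_{l\neq0}\sigma(I^l)\av{|f|}{I^l}^2\Bigr)^{1/2}
 \leq12\|f\|\|g\| .
\]
Hence $\|S_\cC f\|_{L^2(\sigma)}\leq12\|f\|_{L^2(\sigma)}$.

Assign the scale $|y_l|$ to the piece \eqref{eq:Upiece}, and the scale $4$
to the kernel of $X_0$. Dilate the scales when taking copies. Let $U'$ be
the sum of the pieces with scales in $[2\varepsilon,R/2]$. It differs from
the truncation of $U$ only where $|x-y|\approx\varepsilon$ or
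$|x-y|\approx R$. By Lemma~\ref{lem:annular} and Step 3, the difference is
uniformly bounded. It remains to test $U'$.

The operator $U'$ is given by \eqref{eq:U}, with each $\Lambda_I$ replaced
by a partial sum $\Lambda_I'$, and with $f(\bar x)$ possibly omitted. All
scales belonging to $I_j$ are smaller than those belonging to $I_{j+1}$.
Thus $\Lambda_{I_j}'1\in[0,1]$ equals one on an interval of indices $j$ and
zero elsewhere, with at most two exceptions. Consequently,
\begin{equation}\label{eq:alternating}
 \Bigl|\sum_{j\leq j_0}(-1)^j\Lambda_{I_j}'1\Bigr|\leq3
 \quad\text{for every }j_0 .
\end{equation}

Let $Q$ be a rotated cube. Call a node cut if $Q$ contains some but not all
of its $\sigma$-atoms. The convex hull of a cut node contains an endpoint of
$Q\cap\R$, so the cut nodes lie in two chains $\cC_1,\cC_2$. For an
$\omega$-atom $x$, the nodes $I_j$ which are not cut are those with
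$j\leq j_0$, for some $j_0\geq0$. On their $\sigma$-atoms, $\one_Q$ equals
$\one_Q(\bar x)$. By \eqref{eq:alternating},
\[
 |U'\one_Q(x)|\leq v(x)
 \bigl(7\,\one_Q+2S_{\cC_1}\one_Q+2S_{\cC_2}\one_Q\bigr)(\bar x).
\]
The second identity in \eqref{eq:U} gives
$\|U'\one_Q\|_{L^2(\omega)}^2\lesssim\sigma(Q)$.

For dual testing, fix an $\omega$-atom $x$, and let $\cC=\{I_1,\dots,I_N\}$.
Then
\[
 \omega(\{x\})^{1/2}|U'f(x)|
 \leq\sigma(\{\bar x\})^{1/2}\bigl(|f|+2S_\cC f\bigr)(\bar x)
 \leq25\|f\|_{L^2(\sigma)} .
\]
By duality and (a),
\[
 \|(U')^*\one_Q\|_{L^2(\sigma)}
 \leq25\sum_{x\in Q}\omega(\{x\})^{1/2}\leq50\,\omega(Q)^{1/2}.
\]

\medskip
\noindent\emph{Step 5: unboundedness.}
For an internal node $I$ of $X_N$ of stage $j$, put
$h_I=(-1)^{j-1}(\one_{I^0}-\pi_j\one_I)$. These functions are martingale
differences in $L^2(\sigma)$. Hence $f=\sum_Ih_I$ satisfies
\[
 \|f\|_{L^2(\sigma)}^2\leq\sum_I\sigma(I^0)\leq N\sigma(X_N).
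\]
We compute $Uh_I(x)/v(x)$ from \eqref{eq:U} and the identity
$1+2\sum_{i=1}^j(-1)^i=(-1)^j$. For $x\in I^0$, it equals
$(1-\pi_j)+2\pi_j$. For $x\in I\setminus I^0$, it equals $\pi_j$. For
$x\notin I$, it vanishes, because $h_I$ has mean zero. Thus
$Uh_I\geq v\one_{I^0}$ at all $\omega$-atoms. Every $\omega$-atom of $X_N$
lies in $N$ of the sets $I^0$, and therefore
\[
 \|Uf\|_{L^2(\omega)}^2\geq N^2\int_{X_N}v^2\,d\omega
 \geq\tfrac12N^2\sigma(X_N).
\]
Some truncation leaves $U$ unchanged on $X_N$. Hence $\fN_U\geq\sqrt{N/2}$
for every $N$.
\end{proof}

\section{Poisson equations with general sources}\label{sec:9}

Let $n\geq2$ and $\alpha=1$. Let $\Omega$ be a bounded $C^2$ domain with
Dirichlet Green function $G_\Omega$, and let $E\subset\Omega$ be compact. By
the boundary gradient estimate for harmonic functions,
\[
 \nabla_xG_\Omega(x,y)=a_n\bfK^{1,n}(x,y)+B_\Omega(x,y),
\]
where $a_n\neq0$ and $B_\Omega$ is bounded on $\overline\Omega\times E$.
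Following \cite[Section~8]{Dini}, truncate only the first term. Denote the
resulting norm and testing constants by $\fN_{\mathbf G}$,
$\fT_{\mathbf G}$ and $\fT_{\mathbf G}^\dual$. The argument of
\cite[Theorem~8.1]{Dini}, where $E$ is a $C^{1,\mathrm{Dini}}$ curve, now
applies to every source set.

\begin{corollary}
Let $\sigma$ and $\omega$ be finite positive Borel measures on $E$ and
$\overline\Omega$, respectively, and put
$M_\Omega=(\sigma(E)\omega(\overline\Omega))^{1/2}$. Then
\[
 \fN_{\mathbf G}+M_\Omega\approx
 \sqrt{\Aoff}+\fT_{\mathbf G}+\fT_{\mathbf G}^\dual+M_\Omega .
\]
The constants depend only on $n$, $\chi$, $\Omega$ and
$\dist(E,\partial\Omega)$.
\end{corollary}

\begin{proof}
The operator with kernel $B_\Omega$ has Hilbert--Schmidt norm at most
$CM_\Omega$. Each of the three Green constants therefore differs from
$|a_n|$ times the corresponding Riesz constant by at most $CM_\Omega$. Apply
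Theorem~\ref{thm:main}.
\end{proof}

\end{document}
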